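\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=35mm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{thm}[df]{Theorem}
\newtheorem{qu}[df]{Question}
\newtheorem{mt}{Main Theorem}
{\theoremstyle{remark}\newtheorem{rmk}[df]{Remark}}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\FL}{\text{\pounds}}
\newcommand{\dens}{\overline{\delta}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{On relations among finite multiple polylogarithms at roots of unity}
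\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finite multiple polylogarithms of weight at most $w$ are linearly independent at every root of unity of sufficiently large order. This follows from a theorem which lifts relations modulo almost all primes, at a point of small height and large degree, to relations between functions. The same theorem gives infinitely many ordinary primes for the fibres over such points of a generically ordinary family of abelian varieties. We also prove that almost every integer base has infinitely many non-Wieferich primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{finite multiple zeta values} are multiple harmonic sums modulo $p$, regarded as elements of the $\Q$-algebra $\A=\prod_p\F_p/\bigoplus_p\F_p$. According to the Kaneko--Zagier conjecture \cite{KZ}, their relations are exactly those of the symmetric multiple zeta values. Jarossay \cite{Jarossay} studied such relations, for roots of unity of every order, by means of \emph{adjoint multiple zeta values}. Anzawa \cite{Anzawa} proved that the adjoint double shuffle and adjoint reduction relations together are equivalent to the extended double shuffle relations modulo $\pi^2$. On the side of upper bounds, the expected number of relations is now known; see \cite{Seki-basis}.

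The other half of the problem is to show that there are no further relations. Until recently, no finite multiple zeta value of positive weight was known to be nonzero (see \cite{Seki-level}). Matsusaka \cite{Matsusaka} proved that a nonzero one exists in weight $3$ or $5$, and the following theorem appeared soon afterwards.

\begin{thm}[\cite{NW}]\label{thm:known}
Infinitely many primes $p$ do not divide the numerator of the Bernoulli number $B_{p-3}$, and infinitely many primes $p$ satisfy $2^{p-1}\not\equiv1\pmod{p^2}$.
\end{thm}

This is the nonvanishing of one value of weight $3$ and of one alternating value of weight $1$. In this paper, we prove linear independence in arbitrary weight for cyclotomic values of large level. For an index $\bk=(k_1,\dots,k_l)\in\Z_{>0}^l$ of weight $\wt\bk=k_1+\dots+k_l$, put
\[
\FL_{p,\bk}(z):=\sum_{0<m_1<\dots<m_l<p}\frac{z^{m_l}}{m_1^{k_1}\cdots m_l^{k_l}}\in\F_p[z],\qquad \FL_{p,\emptyset}(z):=1.
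\]
For an algebraic number $b$, the residues $\FL_{p,\bk}(b)$ define the \emph{finite multiple polylogarithm} $\FL_{\A,\bk}(b)\in\A\otimes\Q(b)$ (cf.\ \cite{Sakugawa-Seki}). The case $b=1$ gives the finite multiple zeta values, and roots of unity give cyclotomic ones. If $b$ has degree $d$ and absolute logarithmic height $h(b)$, we put
\[
\eps(b):=h(b)+\frac{1+\log d}{d}.
\]
This tends to $0$ for a primitive $N$th root of unity $\zeta_N$, and also for $2^{1/N}$, as $N\to\infty$.

\begin{mt}\label{mt:polylog}
Let $w\ge1$ and $\eps(b)<(384\,w\,8^w)^{-1}$. Then the $2^w$ elements $\FL_{\A,\bk}(b)$ with $\wt\bk\le w$ are linearly independent over $\Q(b)$. In particular, this holds for $b=\zeta_N$ for all sufficiently large $N$.
\end{mt}

We also treat polynomial relations, and we show that a given relation fails for most primes (Theorem~\ref{thm:polylog}). The proof uses a lifting theorem for polynomial solutions of differential systems modulo $p$ (Theorem~\ref{thm:lift}). Hasse invariants are solutions of this kind, and we obtain a second application.

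\begin{mt}\label{mt:ord}
Let $\X$ be an abelian scheme over a nonempty open subset $U$ of the affine line over $\Q$. Assume that the generic fibre of $\X$ modulo $p$ is ordinary for a set of primes $p$ of positive upper density. Then there exists $\eps_0>0$ such that $\X_b$ has infinitely many primes of ordinary reduction for every $b\in U(\overline{\Q})$ with $\eps(b)<\eps_0$.
\end{mt}

Every abelian variety over a number field is expected to have infinitely many ordinary primes. This is a weak form of a conjecture of Serre, and a case of the conjecture of Musta\c{t}\u{a} and Srinivas \cite{MS}. It is known in dimension at most $2$ \cite{Ogus} and for certain special Mumford--Tate groups (see \cite{Pink}). We know of no earlier example of a threefold with endomorphism ring $\Z$ for which it holds. Corollary~\ref{cor:hyp} gives such examples in every dimension $g\ge2$.

For rational arguments in weight one, a variant of the argument extends the second part of Theorem~\ref{thm:known} to almost all bases. The statement for every base is known under the $abc$ conjecture \cite{Silverman}.

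\begin{mt}\label{mt:wief}
For all but $O((A\log A)^{2/3})$ positive integers $a\le A$, there are infinitely many primes $p$ with $a^{p-1}\not\equiv1\pmod{p^2}$.
\end{mt}

We do not prove the Kaneko--Zagier conjecture itself, since $b=1$ is outside the range of Main Theorem~\ref{mt:polylog}. Moreover, our densities count rational primes. They give no information on a single residue class modulo $N$, or on the primes of degree one of $\Q(b)$.

The ingredients of the proof are classical. We use an auxiliary polynomial as in Stepanov's method, which Heath-Brown \cite{HB} applied to the truncated logarithm modulo one prime. As in Dobrowolski's work \cite{Dobrowolski}, it is constructed over $\Z$ with small height and then used for many primes. The elimination step comes from the theory of $G$-functions \cite{Bombieri}. The form of the lifting theorem is modelled on Beukers's theorem for $E$-functions \cite{Beukers}.

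\section{Preliminaries}

\subsection*{Congruences and densities}
Let $E$ be a number field. A congruence modulo $p$ in $E$ means a congruence modulo every prime ideal above $p$. We ignore the finitely many primes which ramify or occur in denominators. Thus an element of $\A\otimes E$ is zero if and only if its components vanish modulo $p$ for all large $p$.

For a set $S$ of primes, we put
\[
\dens(S):=\limsup_{X\to\infty}\frac1X\sum_{p\in S,\ p\le X}\log p .
\]
By the prime number theorem, this is the upper natural density of $S$.

\subsection*{Siegel's lemma}
The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. The \emph{height} of a linear form is the absolute logarithmic projective height of its coefficient vector, taken with the maximum norm.

\begin{lem}[{\cite[Theorem~2.9.19]{BG}}]\label{lem:Siegel}
Let $[E:\Q]=d$. Any $M$ linear forms over $E$ in $V>dM$ variables, each of height at most $H$, have a common zero $x\in\Z^V\setminus\{0\}$ with
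\[
\log\max_i|x_i|\le\frac{dM}{V-dM}\Bigl(H+\frac12\log V\Bigr).
\]
\end{lem}

\subsection*{Differential systems}
Let $T\in\Z[z]$ be nonzero, and let $\Gamma\in M_r(\Q(z))$ satisfy $T\Gamma\in M_r(\Z[z])$. We consider the system $F'=\Gamma F$ for column vectors $F$. For a row vector $P$, put
\[
\nabla P:=P'+P\Gamma,
\]
so that $(PF)'=(\nabla P)F$ for every solution $F$. Define $\Gamma_0=I$ and $\Gamma_{j+1}=\Gamma_j'+\Gamma_j\Gamma$. By induction on $j$,
\begin{equation}\label{eq:Leibniz}
\frac{\nabla^jP}{j!}=\sum_{i=0}^j\frac{P^{(i)}}{i!}\,\frac{\Gamma_{j-i}}{(j-i)!}.
\end{equation}

\begin{df}\label{df:bounded}
Let $\gamma\ge1$ and $c>0$.
\begin{enumerate}
\item The system is \emph{$\gamma$-bounded} if, for every $n\ge1$, there is an integer $q_n\ge1$ with the following property. For $0\le j\le n$, the entries of $q_nT^n\Gamma_j/j!$ lie in $\Z[z]$, and have degree at most $\gamma n$ and length at most $e^{\gamma n}$.
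\item A \emph{family of solutions of slope $c$} consists of vectors $F_p\in\F_p[z]^r$, given for all large primes $p$, such that $F_p'=\Gamma F_p$ and $\deg F_p\le cp$.
\end{enumerate}
\end{df}

\begin{rmk}\label{rmk:Galochkin}
\emph{Galochkin's condition} says that the coefficients of the polynomials $T^j\Gamma_j/j!$ for $j\le n$ have a common denominator of size $e^{O(n)}$. It implies $\gamma$-boundedness for some $\gamma$. Indeed, $G_j=T^j\Gamma_j$ satisfies $G_{j+1}=TG_j'-jT'G_j+G_j(T\Gamma)$. Hence its entries have degree $O(j)$ and length at most $j!\,e^{O(j)}$.
\end{rmk}

Let $b$ be an algebraic number with $T(b)\ne0$, and put $E=\Q(b)$. For a $\Q(z)$-subspace $\M$ of the space $\Q(z)^r$ of row vectors, put
\[
\M(b):=\{Q(b)\mid Q\in\M\cap\Q[z]^r\}.
\]
This is an $E$-subspace of $E^r$. We call $\M$ \emph{stable} if $\nabla\M\subset\M$.

\begin{lem}\label{lem:smallest}
For $\lambda\in E^r$, there is a smallest stable subspace $\M_\lambda$ with $\lambda\in\M_\lambda(b)$.
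\end{lem}

\begin{proof}
Put $O=E[[z-b]]$ and $K=E((z-b))$. Since $\M\cap\Q[z]^r$ is a direct summand of $\Q[z]^r$, a basis of it is an $O$-basis of $K\M\cap O^r$. Hence $\M(b)$ is the set of values at $b$ of the elements of $K\M\cap O^r$.

Let $\widehat\lambda\in O^r$ be the unique vector with $\nabla\widehat\lambda=0$ and $\widehat\lambda(b)=\lambda$. If $Q\in\Q[z]^r$ and $Q(b)=\lambda$, then
\[
\widehat\lambda=\sum_{j\ge0}\frac{(b-z)^j}{j!}\nabla^jQ .
\]
Therefore, for stable $\M$, we have $\lambda\in\M(b)$ if and only if $\widehat\lambda\in K\M$. The latter condition is preserved under intersections.
\end{proof}

\section{The differential system of finite multiple polylogarithms}

Let $\Li_{\bk}(z)\in\Q[[z]]$ be the multiple polylogarithm, defined by the same sum as $\FL_{p,\bk}(z)$ without the condition $m_l<p$. Then
\begin{equation}\label{eq:trunc}
\FL_{p,\bk}(z)\equiv\Li_{\bk}(z)\pmod{(p,z^p)}.
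\end{equation}
We use two standard facts. The series $\Li_{\bk}$, including $\Li_\emptyset=1$, are linearly independent over $\mathbb{C}(z)$ \cite{DDMS}. By the shuffle product formula, a product of two of them is a $\Z$-linear combination of such series.

Put $C_{p,\bk}(z):=z^p\FL_{p,\bk}(1)$. Differentiating term by term, and summing a geometric progression in the second case, we obtain in $\F_p(z)$
\begin{equation}\label{eq:ode}
\begin{aligned}
\FL_{p,(\bk,k+1)}'&=\frac{\FL_{p,(\bk,k)}}{z}\qquad(k\ge1),\\
\FL_{p,(\bk,1)}'&=\frac{\FL_{p,\bk}-C_{p,\bk}}{1-z}-\frac{C_{p,\bk}}{z},\qquad C_{p,\bk}'=0.
\end{aligned}
\end{equation}
Fix $w\ge1$. There are $2^w$ indices of weight at most $w$. Let $L_p$ be the column vector with the $2^{w+1}$ entries $\FL_{p,\bk}$ and $C_{p,\bk}$ for these indices.

\begin{lem}\label{lem:polylog}
For $t\ge1$, the tensor powers $L_p^{\otimes t}$ form a family of solutions of slope $t$ of a $4wt$-bounded system of rank $2^{(w+1)t}$, with $T=z(1-z)$.
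\end{lem}

\begin{proof}
The entries have degree at most $tp$. By \eqref{eq:ode} and the Leibniz rule, $L_p^{\otimes t}$ solves a system
\[
\Gamma=\frac{A_0}{z}+\frac{A_1}{1-z}
\]
with integer matrices $A_0,A_1$ independent of $p$. In each row, the sum of the absolute values of the entries is at most $t$ for $A_0$ and at most $2t$ for $A_1$. Give $\FL_{p,\bk}$ and $C_{p,\bk}$ the weight $\wt\bk$. Both matrices lower the total weight by one, so every product of more than $wt$ of them is zero.

The series $Y=\sum_jY_jx^j$ with $Y_j=\Gamma_j/j!$ satisfies $\partial_xY=\Gamma(z+x)Y$. Thus
\[
jY_j=\sum_{i=1}^j\Bigl(\frac{(-1)^{i-1}A_0}{z^i}+\frac{A_1}{(1-z)^i}\Bigr)Y_{j-i}.
\]
For $1\le j\le n$, it follows that $Y_j$ is a sum of terms
\[
\frac{\pm A_{a_1}\cdots A_{a_l}}{j_1\cdots j_l\,z^u(1-z)^{j-u}}\qquad(0\le u\le j),
\]
indexed by $j=j_1>\dots>j_l\ge1$ with $l\le wt$ and by $a_1,\dots,a_l\in\{0,1\}$. Take $q_n=\lcm(1,\dots,n)^{wt}\le4^{wtn}$. Then the entries of $q_nT^nY_j$ lie in $\Z[z]$ and have degree at most $2n$. There are at most $2^n$ sequences $(j_i)$, and $T^n/(z^u(1-z)^{j-u})$ has length at most $2^n$. So the entries have length at most
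\[
4^{wtn}\cdot2^n\cdot2^n\cdot(3t)^n\le e^{4wtn}.
\]
The same bounds hold for $j=0$.
\end{proof}

\section{The differential system of Hasse invariants}

Let $\X\to U$ be an abelian scheme of relative dimension $g$, where $U$ is a nonempty open subset of the affine line over $\Q$. For suitable $T\in\Z[z]$, it extends, after shrinking $U$, to an abelian scheme over $\Z[z,1/T]$.

\begin{lem}\label{lem:Hasse}
After enlarging $T$, there exist a $\gamma$-bounded system, for some $\gamma$, and a family of solutions $(F_p)$ of some slope, with the following properties.
\begin{enumerate}
\item The only stable subspaces are $0$ and $\Q(z)^r$.
\item For large $p$ and $\beta\in\overline{\F}_p$ with $T(\beta)\ne0$, the fibre $\X_\beta$ is ordinary if and only if the first entry of $F_p(\beta)$ is nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the relative de Rham cohomology of $\X$ in degree $g$, with the Gauss--Manin connection and the horizontal cup product pairing $\langle\ ,\ \rangle$. Enlarging $T$, choose generators $\omega$ of $H^0(\Omega^g)\subset H$ and $\eta$ of $H^g(\mathcal O)$ which are dual to each other. Let $\Gamma$ be the companion matrix of the minimal differential equation of $\omega$, of order $r$. We enlarge $T$ so that $T\Gamma$ has entries in $\Z[z]$. Then $(\Q(z)^r,\nabla)$ is the differential module generated by $\omega$. Picard--Fuchs equations satisfy Galochkin's condition \cite[Appendix to Chapter~V]{Andre}, so Remark~\ref{rmk:Galochkin} applies.

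By \cite[Proposition~1.13]{Deligne}, the complex variation of Hodge structure underlying $H$ is a direct sum of subvariations with irreducible monodromy. Its part of type $(g,0)$ has rank one, so it lies in a single summand. Hence the module generated by $\omega$ has irreducible monodromy. This proves (1).

Modulo $p$, Frobenius sends $\eta$ to $h_p\eta$, where $h_p\in\F_p[z,1/T]$ is the Hasse invariant. Its zeros are the non-ordinary fibres. The image $u_p\in H/pH$ under Frobenius of a lift of $\eta$ is horizontal, and $h_p=\langle\omega,u_p\rangle$. Consequently $h_p$ satisfies the differential equation of $\omega$. This is the Igusa--Manin theorem; see \cite[\S2.3]{Katz}.

It remains to bound the poles of $h_p$. We have $H^1(\mathcal O)=\Lie\X^\vee$, and Frobenius corresponds to the $p$th power map of this Lie algebra \cite[\S15]{Mumford}. Spread out the N\'eron model of $\X^\vee$ to a smooth group scheme $\mathcal G$ over $\mathbb P^1_{\Z[1/m]}$, for some $m$. The $p$th power map is defined on all of $\Lie\mathcal G$ modulo $p$. Hence $h_p\eta^{1-p}$ is a regular section of $(\det\Lie\mathcal G)^{1-p}$. Since $\eta$ is a fixed rational section, all poles of $h_p$, including the one at infinity, have order $O(p)$. For a sufficiently large fixed integer $a$, the vector
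\[
F_p:=T^{ap}\cdot{}^t(h_p,h_p',\dots,h_p^{(r-1)})
\]
is therefore polynomial of degree $O(p)$. It is a solution because $(T^{ap})'=0$, and it satisfies (2).
\end{proof}

\section{The lifting question and the main theorems}

\subsection*{The lifting question}
Linear independence of finite polylogarithms and the existence of ordinary primes are both cases of the following question.

\begin{qu}\label{qu:lift}
Let $(F_p)$ be a family of solutions, and suppose that $\lambda F_p(b)\equiv0\pmod p$ for all large $p$. Is this relation the value at $z=b$ of a relation $QF_p=0$ between polynomials?
\end{qu}

Our answer is affirmative, outside a set of primes of small density, when $\eps(b)$ is small. The bound does not depend on $\lambda$.

\begin{thm}\label{thm:lift}
Let $(F_p)$ be a family of solutions of slope $c$ of a $\gamma$-bounded system of rank $r$. Let $b$ be algebraic with $T(b)\neq0$, and let $\lambda\in\Q(b)^r$. Denote by $\mathcal E$ the set of primes $p$ such that
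\[
\lambda F_p(b)\equiv0\pmod p,\qquad\text{but}\qquad QF_p\ne0\ \text{ for some }Q\in\M_\lambda\cap\Z[z]^r.
\]
Then
\[
\dens(\mathcal E)\le12\,c\,\gamma\,r^3\,\eps(b).
\]
\end{thm}

\begin{rmk}
For roots of unity, the dependence on $d$ is optimal up to the logarithm. Take $\Gamma=0$, $F_p={}^t(1,z^p)$, $b=\zeta_N$ with $N\ge3$, and $\lambda=(\zeta_N,-1)$. Then $\M_\lambda=\Q(z)^2$, and $\mathcal E$ consists of the primes $p\equiv1\pmod N$. Its density is $1/d$.
\end{rmk}

\subsection*{Main Theorems}
We now give the quantitative forms of Main Theorems~\ref{mt:polylog} and~\ref{mt:ord}.

\begin{thm}\label{thm:polylog}
Let $b\ne0,1$ be algebraic. Let $f$ be a polynomial over $\Q(b)$ of degree at most $t\ge1$, in variables indexed by the $\bk$ with $1\le\wt\bk\le w$. Assume that the power series $f\bigl((\Li_{\bk}(z))_{\bk}\bigr)$ is nonzero. Then the primes $p$ with
\[
f\bigl((\FL_{p,\bk}(b))_{\bk}\bigr)\equiv0\pmod p
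\]
form a set of upper density at most $48\,w\,t^2\,8^{(w+1)t}\,\eps(b)$.
\end{thm}

\begin{thm}\label{thm:ord}
Let $\X\to U$ be as in Section~4, and let $\mathcal P$ be the set of primes modulo which its generic fibre is ordinary. There is a constant $C$ with the following property. For every $b\in U(\overline\Q)$, the primes $p\in\mathcal P$ above which $\X_b$ has no prime of ordinary reduction form a set of upper density at most $C\eps(b)$.
\end{thm}

\begin{cor}\label{cor:hyp}
Let $g\ge2$. If $\eps(b)$ is sufficiently small in terms of $g$, then the Jacobian of
\[
y^2=x^{2g+1}-x-b
\]
has infinitely many primes of ordinary reduction. This applies to $b=\zeta_N$ for all large $N$. It also applies to infinitely many $b$ for which the Jacobian has endomorphism ring $\Z$ over $\overline\Q$.
\end{cor}

\section{A proof of Theorem~\ref{thm:lift}}

Put $E=\Q(b)$ and $d=[E:\Q]$. The case $\lambda=0$ is trivial. After scaling and renumbering, we may assume that $\lambda_1=1$. For a large integer $n$, put
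\[
D:=\Bigl\lfloor\Bigl(1-\frac1{2r}\Bigr)dn\Bigr\rfloor,\qquad X:=\frac{dn}{2rc},\qquad B:=(d+\gamma)h(b)+\gamma+1+\log d.
\]
In this section, implied constants may depend on all the data except $n$ and $p$.

\subsection*{An auxiliary vector}

\begin{lem}\label{lem:aux}
There is a nonzero $P\in\Z[z]^r$ of degree at most $D$ such that
\begin{equation}\label{eq:aux}
(\nabla^jP)(b)\in E\lambda\qquad(0\le j<n),
\end{equation}
and whose coefficients have absolute value at most $\exp\bigl(2rBn+O(\log n)\bigr)$.
\end{lem}

\begin{proof}
Condition \eqref{eq:aux} consists of the $M=(r-1)n$ linear equations
\[
(\nabla^jP)_i(b)-\lambda_i(\nabla^jP)_1(b)=0\qquad(2\le i\le r,\ 0\le j<n)
\]
in the $V=r(D+1)$ coefficients of $P$. Since $V>(r-\frac12)dn$, we have
\[
V-dM>\frac{dn}2,\qquad\frac{dM}{V-dM}\le2r.
\]
Multiply each equation by $q_nT(b)^n/j!$. Let $v$ be a standard basis vector and $m\le D$. By \eqref{eq:Leibniz},
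\[
\frac{q_nT^n}{j!}\nabla^j(z^mv)=\sum_{i=0}^{\min(j,m)}\binom mi z^{m-i}\,v\,\frac{q_nT^n\Gamma_{j-i}}{(j-i)!}.
\]
Its entries lie in $\Z[z]$, have degree at most $(d+\gamma)n$, and have length at most
\[
e^{\gamma n}\sum_{i=0}^n\binom{dn}{i}\le e^{\gamma n}(ed)^n.
\]
Estimating their values at $b$ at each place of $E$, we find that every equation has height at most
\[
(d+\gamma)n\,h(b)+\gamma n+n(1+\log d)+h(\lambda_i)+\log2=Bn+O(1).
\]
The assertion follows from Lemma~\ref{lem:Siegel}.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $n$ be sufficiently large. If $n<p<X$ and $\lambda F_p(b)\equiv0\pmod p$, then $PF_p=0$ in $\F_p[z]$.
\end{lem}

\begin{proof}
Since $p>n$ is large, $b$ and $\lambda$ are integral at $p$, and $T(b)$ is a unit at $p$. Moreover, the reductions of $b$ at the primes above $p$, with their conjugates over $\F_p$, are $d$ distinct elements $\beta\in\overline\F_p$.

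Put $R=PF_p$, so that $R^{(j)}=(\nabla^jP)F_p$. For $j<n$, condition \eqref{eq:aux} gives $(\nabla^jP)(b)=\mu_j\lambda$, where $\mu_j=(\nabla^jP)_1(b)$ is integral at $p$. Hence $R^{(j)}(\beta)=0$ for all $j<n$ and all $\beta$. As $p>n$, each $\beta$ is a zero of $R$ of multiplicity at least $n$. On the other hand,
\[
\deg R\le D+cp<dn.
\]
Therefore $R=0$.
\end{proof}

\subsection*{Elimination}

Let $\M$ be the $\Q(z)$-span of $P,\nabla P,\nabla^2P,\dots$. It is a stable subspace.

\begin{lem}\label{lem:contains}
We have $\M_\lambda\subset\M$.
\end{lem}

\begin{proof}
Since $P\ne0$ and $\deg P<dn$, the $n$th power of the minimal polynomial of $b$ does not divide $P$. So the least $j$ with $P^{(j)}(b)\neq0$ satisfies $j<n$. For this $j$, formula \eqref{eq:Leibniz} gives $(\nabla^jP)(b)=P^{(j)}(b)$. By \eqref{eq:aux}, this is a nonzero multiple of $\lambda$. Since $T^j\nabla^jP\in\M\cap\Z[z]^r$, we get $\lambda\in\M(b)$. Now apply Lemma~\ref{lem:smallest}.
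\end{proof}

\begin{lem}\label{lem:elim}
There is a nonzero integer $\Theta$, with $\log|\Theta|\le2r^2Bn+O(\log n)$, which has the following property. If $p$ is large, $p\nmid\Theta$ and $PF_p=0$, then $QF_p=0$ for every $Q\in\M\cap\Z[z]^r$.
\end{lem}

\begin{proof}
Put $s=\dim\M\le r$. The vectors $P_j=T^j\nabla^jP\in\Z[z]^r$ with $0\le j<s$ form a basis of $\M$. Their entries have length at most $\exp\bigl(2rBn+O(\log n)\bigr)$. Let $W\in\Z[z]$ be a nonzero $s\times s$ minor of the matrix with rows $P_j$, and let $\Theta$ be a nonzero coefficient of $W$. Then $\Theta$ satisfies the stated bound.

For $Q\in\M\cap\Z[z]^r$, Cramer's rule gives $WQ=\sum_ja_jP_j$ with $a_j\in\Z[z]$. If $PF_p=0$, then $P_jF_p=T^j(PF_p)^{(j)}=0$ for all $j$. Hence $W\cdot QF_p=0$ in $\F_p[z]$. If $p\nmid\Theta$, then $W$ is nonzero modulo $p$, and so $QF_p=0$.
\end{proof}

\subsection*{Conclusion}

By Lemmas~\ref{lem:vanish}, \ref{lem:contains} and~\ref{lem:elim}, every $p\in\mathcal E$ with $n<p<X$ divides $\Theta$. Therefore
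\[
\sum_{p\in\mathcal E,\ p<X}\log p\le\sum_{p\le n}\log p+\log|\Theta|\le\bigl(1+2r^2B+o(1)\bigr)n.
\]
The set $\mathcal E$ does not depend on $n$, and the ratio of consecutive values of $X$ tends to $1$. Dividing by $X$ and using $1\le B\le2\gamma d\,\eps(b)$, we obtain
\[
\dens(\mathcal E)\le\frac{2rc}{d}(1+2r^2B)\le\frac{6cr^3B}{d}\le12c\gamma r^3\eps(b).
\]
This proves Theorem~\ref{thm:lift}.\qed

\section{Proofs of the Main Theorems}

\subsection*{Finite multiple polylogarithms}

\begin{proof}[Proof of Theorem~\ref{thm:polylog} and Main Theorem~\ref{mt:polylog}]
We use the system of Lemma~\ref{lem:polylog}, with $F_p=L_p^{\otimes t}$. Each entry of $F_p$ is a product of $t$ entries of $L_p$. Since $\FL_{p,\emptyset}=1$, we can write
\[
f\bigl((\FL_{p,\bk}(b))_{\bk}\bigr)=\lambda F_p(b),
\]
where $\lambda$ is obtained from the coefficients of $f$ and is supported on the products of entries of type $\FL$.

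Define a linear map $\Sigma$ over $\Z$, from row vectors to formal linear combinations of indices, as follows. The basis vector belonging to $\FL_{p,\bk_1}\cdots\FL_{p,\bk_t}$ is sent to the expansion of $\Li_{\bk_1}\cdots\Li_{\bk_t}$ in the series $\Li_{\bk}$. A basis vector involving some $C_{p,\bk}$ is sent to $0$. The assumption on $f$ says that $\Sigma(\lambda)\ne0$.

Choose $Q\in\M_\lambda\cap\Z[z]^r$ such that $Q(b)$ is a nonzero integer multiple of $\lambda$. Then $\Sigma(Q)\neq0$, because its value at $b$ is nonzero. By the linear independence of multiple polylogarithms, the series
\[
S(z):=\sum_{\bk}\Sigma(Q)_{\bk}(z)\Li_{\bk}(z)\in\Q[[z]]
\]
is nonzero. By \eqref{eq:trunc} and $z^p\mid C_{p,\bk}$, we have $QF_p\equiv S\pmod{(p,z^p)}$. The first nonzero coefficient of $S$ is a unit at every large prime. Hence $QF_p\ne0$ for all large $p$.

Thus every large prime with $\lambda F_p(b)\equiv0$ belongs to $\mathcal E$. Theorem~\ref{thm:lift} bounds the upper density of these primes by
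\[
12\cdot t\cdot4wt\cdot8^{(w+1)t}\eps(b).
\]
This proves Theorem~\ref{thm:polylog}.

For $t=1$, the bound is $384\,w\,8^w\eps(b)$, and every nonzero $f$ satisfies the assumption. A relation in $\A\otimes\Q(b)$ holds for a set of primes of density $1$. Since $\eps(0)=\eps(1)=1$, Main Theorem~\ref{mt:polylog} follows.
\end{proof}

\subsection*{Ordinary primes}

\begin{proof}[Proof of Theorem~\ref{thm:ord} and Main Theorem~\ref{mt:ord}]
Take the system of Lemma~\ref{lem:Hasse} and $\lambda=(1,0,\dots,0)$. Suppose that $T(b)\ne0$. By Lemma~\ref{lem:Hasse}~(1), we have $\M_\lambda=\Q(z)^r$. Let $p\in\mathcal P$ be large, and suppose that $\X_b$ has no ordinary prime above $p$. By Lemma~\ref{lem:Hasse}~(2), we have $\lambda F_p(b)\equiv0\pmod p$ and $\lambda F_p\ne0$. So $p\in\mathcal E$, and Theorem~\ref{thm:lift} gives the required bound. For the finitely many zeros $b$ of $T$, we enlarge $C$ so that $C\eps(b)\ge1$.

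For Main Theorem~\ref{mt:ord}, take $\eps_0=\dens(\mathcal P)/C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $p\equiv1\pmod{4g}$. The $(i,j)$ entry of the Cartier--Manin matrix of $y^2=x^{2g+1}-x$ is the coefficient of $x^{ip-j}$ in $x^{(p-1)/2}(x^{2g}-1)^{(p-1)/2}$, where $1\le i,j\le g$. It vanishes for $i\neq j$, by considering exponents modulo $2g$. For $i=j$, it equals
\[
\pm\binom{(p-1)/2}{(2i-1)(p-1)/(4g)}\not\equiv0\pmod p.
\]
So the fibre at $0$ is ordinary modulo $p$, and hence so is the generic fibre. Main Theorem~\ref{mt:ord} now gives the first assertion.

The polynomial $x^{2g+1}-x-1$ has Galois group $S_{2g+1}$ over $\Q$ \cite{Osada}. Choose primes $\ell_1,\dots,\ell_u$, not dividing its discriminant, whose Frobenius elements represent all conjugacy classes. Put $a=1+\ell_1\cdots\ell_u$ and $b=a^{1/m}$ for a large prime $m$. Then $b$ has degree $m$, and $\eps(b)\to0$ as $m\to\infty$.

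The polynomial $z^m-a$ has the simple root $1$ modulo $\ell_i$. Hence $\Q(b)$ has a prime with residue field $\F_{\ell_i}$ at which $b\equiv1$. The Galois group of $x^{2g+1}-x-b$ over $\Q(b)$ therefore meets every conjugacy class of $S_{2g+1}$, and so it equals $S_{2g+1}$. By Zarhin's theorem \cite{Zarhin}, this implies that the Jacobian has endomorphism ring $\Z$ over $\overline\Q$.
\end{proof}

\subsection*{Non-Wieferich primes}

Rational points have large height, so Theorem~\ref{thm:lift} does not apply to them. We compensate by using products of two finite logarithms. Let $A\ge2$, and let $\mathcal W$ be the set of positive integers $a\le A$ such that $a^{p-1}\equiv1\pmod{p^2}$ for all large $p$. Put $J=\lceil64\log A\rceil$.

\begin{lem}\label{lem:triples}
Let $0<s_1<s_2$ be integers, and let $\mathcal B$ be the set of integers $b$ with $b,\ b+s_1,\ b+s_2\in\mathcal W$. Then $K:=\#\mathcal B\le56J^2$.
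\end{lem}

\begin{proof}
We may assume that $K\geq1$. For $i=1,2$ and $b\in\mathcal B$, put
\begin{align*}
\ell_{i,p}(z)&:=\frac{(z+s_i)^p-z^p-s_i}{p}\in\Z[z],\\
\Lambda_{i,b}(x)&:=(b+s_i)\log\Bigl(1+\frac{x}{b+s_i}\Bigr)-b\log\Bigl(1+\frac xb\Bigr).
\end{align*}
For large $p$, we have $\ell_{i,p}(b)\equiv0\pmod p$, because $b$ and $b+s_i$ lie in $\mathcal W$. We also have $\ell_{i,p}'=(z+s_i)^{p-1}-z^{p-1}$, and $(a+x)^{p-1}\equiv a/(a+x)\pmod{(p,x^p)}$ for $p\nmid a$. Hence
\begin{equation}\label{eq:germ}
\ell_{i,p}(b+x)\equiv\Lambda_{i,b}(x)\pmod{(p,x^p)}.
\end{equation}

For large $n$, put $D=\lceil2Kn/J^2\rceil$. Let $P\in\Z[z,X_1,X_2]$ have degree less than $D$ in $z$ and less than $J$ in each $X_i$. Put
\[
R_b(x):=P\bigl(b+x,\Lambda_{1,b}(x),\Lambda_{2,b}(x)\bigr).
\]
Let $\rho_{b,j}$ be the coefficient of $x^j$ in $R_b$, multiplied by
\[
\bigl(b(b+s_1)(b+s_2)\bigr)^j\lcm(1,\dots,j)^{2J}.
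\]
The series $\Lambda_{i,b}$ have no constant term, and their coefficients have absolute value at most $1$. So $\rho_{b,j}$ is a linear form in the coefficients of $P$, with integer coefficients of absolute value at most
\[
(2A)^D(2A^34^{2J})^j\le e^{G(j)},\qquad G(j):=2D\log A+j(4\log A+3J).
\]
There are $J^2D\ge2Kn$ unknowns. By Lemma~\ref{lem:Siegel}, we can choose $P\neq0$, with coefficients bounded by $\exp\bigl(G(n)+O(\log n)\bigr)$, such that $\rho_{b,j}=0$ for all $b\in\mathcal B$ and $j<n$.

Logarithms with distinct branch points are algebraically independent over $\Q(x)$. Hence so are $\Lambda_{1,b}$ and $\Lambda_{2,b}$, and $R_b\ne0$. Let $m\ge n$ be the least order of vanishing of the $R_b$, and choose $b_0$ with $\rho:=\rho_{b_0,m}\ne0$. Then
\[
\log|\rho|\le2G(m)+O(\log m).
\]

Let $m<p<(Km-D)/(2J)$. The polynomial $P(z,\ell_{1,p},\ell_{2,p})$ has degree less than $D+2Jp<Km$. By \eqref{eq:germ}, its reduction vanishes to order $m$ at the $K$ points of $\mathcal B$. So this reduction is zero, and \eqref{eq:germ} shows that $p\mid\rho$.

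We have $D\le(2K/J^2+o(1))m$. Letting $n\to\infty$, the prime number theorem gives
\[
\frac{K}{4J}-1\le\frac{8K\log A}{J^2}+8\log A+6J\le\frac K{8J}+\frac J8+6J.
\]
Therefore $K\le56J^2$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt:wief}]
Every subset of $\mathcal W$ with three elements has the form $\{b,b+s_1,b+s_2\}$ with $0<s_1<s_2<A$. By Lemma~\ref{lem:triples},
\[
\binom{\#\mathcal W}{3}\le56A^2J^2.
\]
Hence $\#\mathcal W=O((A\log A)^{2/3})$.
\end{proof}

\end{document}
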